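\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\D}{{\cal D}}
\newcommand{\A}{{\cal A}}
\newcommand{\err}{{\cal E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\title{The diameter of long-range percolation on finite cycles and boxes, to second order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For long-range percolation with exponent $d<s<2d$ on a cycle, torus or box of
side $N$, we show that the diameter is $(1+o(1))\varphi(N)(\log N)^\Delta$,
where $\Delta=1/\log_2(2d/s)$ and $\varphi$ is periodic in $\log\log N$. The
diameter exceeds the typical distance by an amount of exact order
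$(\log N)^{\Delta-1}\log\log N+(\log N)^{1/d}$.
\end{abstract}

\section{Introduction}

In a network with shortcuts, a message passes quickly between two typical
sites. A message that has to reach everybody takes longer, since some sites lie
far from all shortcuts and some pairs of sites are simply unlucky. We ask how
much longer it takes when the network is a lattice, and a shortcut of length $r$
is present with probability of order $r^{-s}$.

Benjamini and Berger \cite{BB} began the study of the diameter of this graph on
the cycle $\Z/N\Z$. They showed that it is bounded for $s<1$, linear in $N$ for
$s>2$, and between $C\log N$ and $(\log N)^\delta$ for $1<s<2$. In the last case
they conjectured that its order is exactly a power of $\log N$.

In dimension $d$, the order of the diameter is now known outside the range
$d<s<2d$. It is bounded for $s<d$ \cite{BKPS}, asymptotic to
$d\log N/\log\log N$ for $s=d$ \cite{CGS,Wu}, a power of $N$ for $s=2d$
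\cite{DS,Ba}, and linear for $s>2d$ \cite{Be}. For $d<s<2d$, Biskup showed that
both the typical distance \cite{B1} and the diameter \cite{B2} are
$(\log N)^{\Delta+o(1)}$. The estimate for the typical distance was sharpened by
Biskup and Lin \cite{BL} and by Biskup and Krieger \cite{BKr}. To our knowledge
the estimate for the diameter has not been improved. It is asked in
\cite[Section 2.2]{BKr} whether exceptional vertices change its order.

We show that they do not even change the leading constant, and we find the order
of the correction that they cause. Section \ref{model} defines the model and
Section \ref{results} states the results. Sections \ref{volume}--\ref{regular}
deal with the volume of balls, and Section \ref{worst} with the worst starting
points. The theorems are proved in Section \ref{proofs}. We close with some open
questions.

\section{The model}\label{model}

Fix $d\ge1$ and $d<s<2d$. Write $|x|$ for the sup norm and
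$\Lambda(x,r)=\{y:|y-x|\le r\}$. Let $J:\Z^d\setminus\{0\}\to(0,\infty]$ satisfy
$J(x)=J(-x)$, with $J=\infty$ on the $2d$ unit coordinate vectors and
$$\beta_1|x|^{-s}\le J(x)\le\beta_2|x|^{-s}$$
elsewhere, for some $\beta_1,\beta_2>0$. Join $x,y\in\Z^d$ with probability
$1-e^{-J(x-y)}$, independently for different pairs. In particular all lattice
edges are present. The \emph{length} of the edge $xy$ is $|x-y|$.

The \emph{box} of side $N$ is the subgraph induced on $\{0,\dots,N-1\}^d$. The
\emph{torus} of side $N$ is the graph on $(\Z/N\Z)^d$ built in the same way from
$J_N(x)=\max_{k\in\Z^d}J(x+Nk)$; there $|x|$ denotes the least norm of a lift of
$x$. For $d=1$ and $J(x)=\beta|x|^{-s}$ ($|x|\ge2$), the torus is the graph
$G_{s,\beta}(N)$ of \cite{BB}.

We write $D(x,y)$ for the graph distance and $B(x,n)=\{y:D(x,y)\le n\}$. The
distance in the subgraph induced on a set $\Gamma$ is $D_\Gamma$, and
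$\diam\Gamma$ is the diameter of that subgraph. For the model on $\Z^d$ put
$$V_n=\E|B(0,n)|,\qquad T(r)=\min\{n:V_n\ge r^d\}.$$
Throughout,
$$\alpha=\frac ds\in\Big(\frac12,1\Big),\qquad
\Delta=\frac1{\log_2(2d/s)}>1,\qquad \theta=\frac1\Delta,$$
so that $2\alpha=2^\theta$. The positive constants $c,C$ may change from line to
line, and depend only on $d,s,J$ unless we say otherwise. We write $f\asymp g$
for $cg\le f\le Cg$, and ``w.h.p.'' for ``with probability tending to $1$ as
$N\to\infty$''.

Two comparisons will be used. First, $J_N\ge J$, so the box can be coupled to be
a subgraph of the torus. Hence it suffices to prove upper bounds on distances in
the box and lower bounds in the torus. Second,
\begin{equation}\label{lift}
\E|B(x,n)|\le V_n\quad\text{in the torus.}
\end{equation}
To see this, explore the ball breadth first, assigning a lift in $\Z^d$ to each
discovered vertex. To test the pair $uv$, where $u$ has the lift $\tilde u$ and
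$v$ is undiscovered, use the pair $\{\tilde u,\tilde u+z\}$ of $\Z^d$, where $z$
is a lift of $v-u$ that maximizes $J$. Different tests use different pairs, and
the search tree lifts injectively to the graph on $\Z^d$.

\section{The diameter}\label{results}

Let $\D(N)$ be the diameter of the torus, or of the box, of side $N$. Put
$$\err(N)=(\log N)^{\Delta-1}\log\log N+(\log N)^{1/d}.$$

\begin{Theorem}\label{diam}
There is a continuous function $\varphi:(1,\infty)\to(0,\infty)$ with
$\varphi(r^{s/2d})=\varphi(r)$, and there are constants $c,C$, such that the
following hold w.h.p.
\\(A) $|\D(N)-\varphi(N)(\log N)^\Delta|\le C\err(N)$. In particular,
$$\frac{\D(N)}{\varphi(N)(\log N)^\Delta}\to1\quad\text{in probability.}$$
(B) The difference $\D(N)-T\big(N(\log N)^{1/s}\big)$ lies between
$$c(\log N)^{1/d}-C(\log N)^{\Delta-1}\quad\text{and}\quad
C(\log N)^{1/d}+C(\log N)^{\Delta-1}.$$
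(C) If $x,y$ are independent uniformly chosen vertices, then
$$c\,\err(N)\le \D(N)-D(x,y)\le C\err(N).$$
\end{Theorem}

The function $\varphi$ is bounded away from $0$ and $\infty$. So (A) proves the
conjecture of \cite{BB} that $\D(N)=\Theta((\log N)^\gamma)$ for $1<s<2$, with
$\gamma=\Delta$, and answers the question in \cite{BKr}. Part (C) exhibits a
transition inside the polylogarithmic regime. On the cycle, the excess of the
diameter over the typical distance has order $\log N$ for $1<s<\sqrt2$, and order
$(\log N)^{\Delta-1}\log\log N$ for $\sqrt2\le s<2$. In dimension $d$ the
transition is at $s=2^{1/(d+1)}d$.

The proof also gives new information on $\Z^d$. Put $V_{-1}=0$ and
$$\mu_j=V_j-V_{j-1},\qquad
F_n=\sum_{j+k\le n-1}\mu_j\mu_k=\sum_{k=0}^{n-1}\mu_kV_{n-1-k}.$$

\begin{Theorem}\label{typical}
(A) $V_n\asymp F_n^{d/s}$ for $n\ge1$.
\\(B) $T(r)=\varphi(r)(\log r)^\Delta+O\big((\log r)^{\Delta-1}\log\log r\big)$
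as $r\to\infty$.
\\(C) The variables $\big(D(0,x)-T(|x|)\big)/(\log|x|)^{\Delta-1}$ are tight as
$|x|\to\infty$. The support of every subsequential limit is unbounded in both
directions.
\end{Theorem}

The closest earlier results are the following. Biskup and Lin \cite{BL} proved
that $D(0,x)$ has order $(\log|x|)^\Delta$, and obtained the asymptotics
$\varphi(|x|)(\log|x|)^\Delta$ in a continuum model. Biskup and Krieger
\cite{BKr} obtained these asymptotics on $\Z^d$, for most $x$ in a large ball,
when $J(x)\sim\beta\|x\|^{-s}$ for a norm $\|\cdot\|$ and $\beta$ avoids a
countable set. Theorem \ref{typical} has no exceptional $\beta$ and has an error
term. Where both results apply, the two functions $\varphi$ must agree. It is
shown in \cite{BKr} that $\varphi$ is not constant for large $\beta$, so it
cannot be replaced by a constant in Theorem \ref{diam}.

Apart from the Harris inequality and the BK inequality \cite{vdBK}, we quote only
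one result. By \cite[Theorem 1.1]{BL}, if $J(x)=\beta|x|^{-s}$ off the lattice
edges, then $\prob(D(0,x)\le C(\log|x|)^\Delta)\to1$ as $|x|\to\infty$. By
monotonicity the same holds for our $J$. Therefore
\begin{equation}\label{input}
\log V_n\ge cn^\theta\quad\text{for large }n.
\end{equation}

Several ideas come from earlier work. Splitting a path at a long edge underlies
all of \cite{B1,B2,BL,BKr}, and the resulting upper bound on $V_n$ is due to
Trapman \cite{Tr}. Limits along doubly exponential scales appear in \cite{BL}. A
recursion for exponents similar to (\ref{brec}) below is used for large $\beta$
in \cite{BKr}. Hallatschek and Fisher \cite{HF} proposed a heuristic
self-consistency relation, of the same type as Theorem \ref{typical}(A), for a
related growth model.

Our main step is to show that most vertices have balls of volume at least a
\emph{constant} times the mean, at all radii simultaneously. The reason is a
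contraction. If the balls around $z$ of smaller radii have $\kappa$ times their
mean volume, then the ball of radius $n$ has at least $c\kappa^\alpha$ times its
mean volume, with very high probability. Since $\alpha<1$, this exceeds $\kappa$
when $\kappa$ is small.

\section{The volume of balls}\label{volume}

Put $a_n=\log V_n$ and $Q_n=\sum_{j+k=n-1}V_jV_k$. We have $V_1<\infty$ because
$s>d$, and the BK inequality gives
\begin{equation}\label{submult}
V_{m+n}\le V_mV_n.
\end{equation}
Let $B^r(x,n)$ be the ball formed using only edges of length at most $r$, where
$r\ge1$. It lies in $\Lambda(x,nr)$ and is determined by the edges inside that
set. Let $H^r_n(x,y)$ be the event that some self-avoiding path of at most $n$
edges from $x$ to $y$ contains an edge longer than $r$. Split the path at this
edge and apply the BK inequality. Since the expected number of edges longer than
$r$ at a vertex is at most $Cr^{d-s}$, we get
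\begin{equation}\label{long}
\sum_y\prob(H_n^r(x,y))\le Cr^{d-s}Q_n.
\end{equation}
By (\ref{lift}) this also holds in the torus. It follows that
$V_n\le(2nr+1)^d+Cr^{d-s}Q_n$. The choice $r=Q_n^{1/s}$ gives Trapman's bound
\begin{equation}\label{trap}
V_n\le Cn^dQ_n^\alpha,\qquad n\ge1.
\end{equation}

\begin{Proposition}\label{lead}
There is a concave, strictly increasing function $\ell$ on $[0,\infty)$ such that
$\ell(2t)=2\alpha\ell(t)$, $\ell(t)\asymp t^\theta$ and $a_n/\ell(n)\to1$.
\end{Proposition}

\begin{proof}
Let $b_0=0$ and $b_n=a_{n-1}$ for $n\ge1$. By (\ref{trap}), for $n\ge2$,
\begin{equation}\label{brec}
b_n\le\alpha\max_{j+k=n,\ j,k\ge1}(b_j+b_k)+C\log n.
\end{equation}
Let $h$ be the least concave majorant of $(b_n)$ on $[0,\infty)$. It is finite by
(\ref{submult}), and non-decreasing. Call an integer $n$ a \emph{contact point}
if $h(n)=b_n$; then $h$ is affine on any interval that contains no contact point.
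By (\ref{brec}), the right side of the next inequality is a concave majorant of
$(b_n)$, so
\begin{equation}\label{hrec}
h(t)\le2\alpha h(t/2)+C\log(t+2).
\end{equation}
Hence $(2\alpha)^{-m}h(2^mt)+C\sum_{i>m}(2\alpha)^{-i}\log(2^it+2)$ is
non-increasing in $m$. So the limit $\ell(t)=\lim_m(2\alpha)^{-m}h(2^mt)$ exists,
and
\begin{equation}\label{hlow}
\ell(t)\le h(t)+C\log(t+2).
\end{equation}
The function $\ell$ is concave and non-decreasing, and
$\ell(2t)=2\alpha\ell(t)$. By (\ref{input}), $\ell(1)>0$. Thus
$\ell(t)\asymp t^\theta$, and $\ell$ is strictly increasing. The convergence is
uniform on $[1,2]$, so $h(t)/\ell(t)\to1$ and $a_n\le(1+o(1))\ell(n)$. By
concavity,
\begin{equation}\label{conc}
\ell(j)+\ell(k)\le\ell(j+k)/\alpha,\qquad\text{and so}\qquad
Q_n\le e^{(1/\alpha+o(1))\ell(n)}.
\end{equation}

Call $t>0$ \emph{full} if there are integers $n_m$ with $2^{-m}n_m\to t$ and
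$(2\alpha)^{-m}a_{n_m}\to\ell(t)$. The set of full points is closed in
$(0,\infty)$, and $t$ is full if and only if $2t$ is. Since $a_n$ is monotone and
$\ell$ is continuous, it remains to show that every $t>0$ is full.

Suppose that $\ell$ is not affine in any neighborhood of $t$. Then for each
$\delta>0$ the interval $2^m(t-\delta,t+\delta)$ contains a contact point for all
large $m$. So $t$ is full.

Any other $t$ lies in a maximal interval on which $\ell$ is affine. This interval
is compact in $(0,\infty)$, because $\ell(t)\asymp t^\theta$, and its endpoints
are full. So it is enough to prove that if $u<v$ are full and $\ell$ is affine on
$[u,v]$, then $u+v$, and hence $(u+v)/2$, is full.

Let $j=j_m$ and $k=k_m$ be sequences showing that $u$ and $v$ are full. Put
$\tau=(2\alpha)^m$, fix a small $\delta>0$, and let
$r=e^{(\ell(u)+\delta)\tau/d}$. By (\ref{long}) and (\ref{conc}),
$$\E|B(0,j)\setminus B^r(0,j)|\le
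e^{(\ell(u)-\delta(1/\alpha-1)+o(1))\tau}=o(V_j).$$
Since $|B^r(0,j)|\le(2jr+1)^d$, it follows that
$$\prob\big(|B^r(0,j)|\ge V_j/4\big)\ge\frac{V_j}{4(2jr+1)^d}
=e^{-(\delta+o(1))\tau}.$$
The same holds for $k$, with $r'=e^{(\ell(v)+\delta)\tau/d}$. Let
$R=(V_jV_k)^{1/s}$. As $\ell$ is affine on $[u,v]$, we have
$\alpha(\ell(u)+\ell(v))=\ell(u+v)$, and so $R^d=e^{(\ell(u+v)+o(1))\tau}$. For
small $\delta$ this gives $jr+kr'=o(R)$. Thus for $R/2\le|y|\le R$ the balls
$B^r(0,j)$ and $B^{r'}(y,k)$ are determined in disjoint boxes. Given that their
sizes are at least $V_j/4$ and $V_k/4$, an edge joins them with probability at
least $c$. Therefore $V_{j+k+1}\ge cR^de^{-(2\delta+o(1))\tau}$. Since $\delta$
is arbitrary, $u+v$ is full.
\end{proof}

\section{More on the volume}\label{more}

In this section we prove Theorem \ref{typical}(A), together with the estimates on
distances that we need later.

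\subsection{Local balls}

Fix $\eta\le1/4$, a negative power of $2$, so small that
$\ell(\eta t)\le\frac12(1/\alpha-1)\ell(t)$ for all $t$. Put
$\eps=\eta(2\alpha-1)/4$. By concavity,
$\ell(t)-\ell((1-\eta)t)\ge\eta(\ell(2t)-\ell(t))=4\eps\ell(t)$. Define
$$R_n=e^{\ell(n)/d},\qquad r_n=R_n^{1+\eps},\qquad w_n=R_n^{1-2\eps},\qquad
n'=\lfloor(1-\eta)n\rfloor.$$
Then $r_{n'}\le R_n^{1-3\eps}$, so $n'r_{n'}\le w_n$ for large $n$. Also
$\max_{j+k=n-1}V_jV_k\le F_n\le Q_n$, so Proposition \ref{lead} gives
$$V_n=R_n^{d+o(1)},\qquad F_n=R_n^{s+o(1)}.$$

The following notation depends on a large integer $n$. The \emph{local balls}
around $x$ are $B_j(x)=B^{r_j}(x,j)$ for $j\le n'$, and $B_j(x)=B_{n'}(x)$ for
$j>n'$. They are nested, lie in $\Lambda(x,w_n)$, and are determined by the edges
inside $\Lambda(x,w_n)$. Let $X(x)$ be the sequence $(|B_j(x)|)_{j\ge0}$. Let
$\bar V=\E X(0)$, computed in $\Z^d$.

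For sequences $f,g$, with the convention $f_{-1}=g_{-1}=0$, put
$$\langle f,g\rangle=\sum_{j+k\le n-1}(f_j-f_{j-1})(g_k-g_{k-1})
=\sum_{j+k=n-1}(f_j-f_{j-1})g_k.$$
This form is symmetric and bilinear. On non-negative non-decreasing sequences it
is increasing in each argument. We have $F_n=\langle V,V\rangle$. If $f_j$ and
$g_k$ are the sizes of nested sets $S_j$ and $S'_k$, then $\langle f,g\rangle$ is
the number of pairs in $\bigcup_{j+k=n-1}S_j\times S'_k$.

Let $H_j(x,u)$ be the event $H_j^{r_j}(x,u)$ if $j\le n'$, and the event
$\{D(x,u)\le j\}$ if $j>n'$. It is increasing, and it occurs whenever
$u\in B(x,j)\setminus B_j(x)$. Put $U_j=\sum_u\prob(H_j(x,u))\le V_j$. We claim
that, in $\Z^d$ and in the torus,
\begin{equation}\label{error}
\sum_{j+k=n-1}U_jV_k\le R_n^{s-c}\quad\text{for large }n.
\end{equation}
If $j<\eta n$ or $j>n'$, then one of $j,k$ is below $\eta n$. The choice of
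$\eta$ then gives $V_jV_k\le R_n^{(d+s)/2+o(1)}$. For the other $j$, (\ref{long})
and (\ref{conc}) give $U_j\le e^{(1-\eps(1/\alpha-1)+o(1))\ell(j)}$. Hence
$U_jV_k\le R_n^{s+o(1)}e^{-c\ell(\eta n)}$. This proves (\ref{error}).

In $\Z^d$ we have $0\le V_j-\bar V_j\le U_j$. So
$F_n-\langle\bar V,\bar V\rangle=\langle V+\bar V,V-\bar V\rangle\le2R_n^{s-c}$,
and
\begin{equation}\label{half}
\langle\bar V,\bar V\rangle\ge F_n/2\quad\text{for large }n.
\end{equation}

Let $\A_n(x,y)$ be the event that an edge joins $B_j(x)$ to $B_k(y)$ for some
$j,k$ with $j+k=n-1$.

\begin{Lemma}\label{bridge}
In $\Z^d$ or in the torus, let $n$ be large and $\rho=|x-y|\ge R_n^{1-\eps}$.
\\(A) Given the edges inside $\Lambda(x,w_n)$ and inside $\Lambda(y,w_n)$, the
probability that $\A_n(x,y)$ fails is $e^{-Z}$, where
$Z\asymp\langle X(x),X(y)\rangle\rho^{-s}$. Consequently
$$\prob(\A_n(x,y))\le CF_n\rho^{-s},\qquad
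\prob(\A_n(x,y)^c)\ge\exp(-CF_n\rho^{-s}).$$
(B) $\prob\big(D(x,y)\le n,\ \A_n(x,y)^c\big)\le R_n^{s-c}\rho^{-s}$.
\end{Lemma}

\begin{proof}
(A) Since $w_n=o(\rho)$, the two boxes are disjoint. There are
$\langle X(x),X(y)\rangle$ pairs that could realize $\A_n(x,y)$, each of length
$\asymp\rho$ and independent of the conditioning. The sequences $X(x)$ and $X(y)$
are independent, with means at most $V$. Thus $\E Z\le CF_n\rho^{-s}$. Now use
$1-e^{-Z}\le Z$ and Jensen's inequality.

(B) A geodesic from $x$ to $y$ with at most $n$ edges has an edge $uv$ of length
at least $\rho/n$. Suppose that $j$ edges precede it, and put $k=n-1-j$. If
$\A_n(x,y)$ fails, then $u\notin B_j(x)$ or $v\notin B_k(y)$. In the first case
the three parts of the geodesic are disjoint witnesses of $H_j(x,u)$, of the edge
$uv$, and of $\{D(v,y)\le k\}$. The second case is symmetric. By the BK
inequality the probability is at most $C(n/\rho)^s\sum_{j+k=n-1}U_jV_k$. Apply
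(\ref{error}), and note that $n=R_n^{o(1)}$.
\end{proof}

\begin{Lemma}\label{jensen}
In $\Z^d$, let $Y=\langle\bar V,X(0)\rangle$. For large $n$,
$$\E\big[Y^\alpha;\ R_n^{1-\eps/2}\le Y^{1/s}\le R_n^{1+\eps/2}\big]\ge cV_n.$$
\end{Lemma}

\begin{proof}
For every $q>0$ we have $\sum_{y\ne0}\min(1,q|y|^{-s})\le Cq^\alpha$. Let $X,X'$
be independent copies of $X(0)$. Summing Lemma \ref{bridge} over $y$ gives
$$V_n\le CR_n^{d(1-\eps)}+C\,\E\langle X',X\rangle^\alpha+CR_n^{\alpha(s-c)}.$$
The first and last terms are $o(V_n)$. Jensen's inequality in the variable $X'$
alone now gives $V_n\le C\,\E Y^\alpha$.

Values with $Y^{1/s}<R_n^{1-\eps/2}$ contribute $o(V_n)$ to $\E Y^\alpha$. Since
$\E Y\le F_n$, values with $Y^{1/s}>R_n^{1+\eps/2}$ contribute at most
$R_n^{(1+\eps/2)(d-s)}F_n$, which is also $o(V_n)$.
\end{proof}

\subsection{Good vertices}

We use a standard concentration bound (see \cite{Ja}). Let $Z$ be a sum of
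indicators that can be split into $\chi$ families, each consisting of independent
variables. H\"older's inequality gives $\E e^{-Z/\chi}\le e^{-(1-1/e)\E Z/\chi}$,
and so
\begin{equation}\label{holder}
\prob(Z\le\E Z/2)\le\exp(-\E Z/(8\chi)).
\end{equation}

Let $\Omega$ be $\Z^d$ or the box of side $N$. In the box, call $n$
\emph{admissible} if $r_n\le N/4$. In $\Z^d$ every $n$ is admissible. Fix a large
admissible $n_0$. For $z\in\Omega$ we define nested sets $S_n(z)$, for admissible
$n$, as follows. For $n\le n_0$ let $S_n(z)=\Lambda(z,r_n)\cap\Omega$. For
$n>n_0$ let
$$\Omega_n(z)=\big\{y:\ R_n^{1-\eps}\le|y-z|\le R_n^{1+\eps/2},\
\Lambda(y,w_n)\subset\Omega\big\}.$$
For $y\in\Omega_n(z)$, let $I_y$ be the indicator that an edge joins
$S_{j\wedge n'}(z)$ to $B_k(y)$ for some $j+k=n-1$. Put
$$S_n(z)=S_{n-1}(z)\cup\{y\in\Omega_n(z):I_y=1\}.$$
By induction, $S_n(z)$ lies in $\Lambda(z,r_n)\cap\Omega$ and is determined by
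the edges inside that set. Also by induction, with $m_0=\lceil dr_{n_0}\rceil$,
\begin{equation}\label{delay}
D_\Omega(z,y)\le n+m_0\quad\text{for all }y\in S_n(z).
\end{equation}
Call $z$ \emph{$n$-good} if $|S_j(z)|\ge\kappa V_j$ for all $j\le n$. Call it
\emph{good} if it is $n$-good for every admissible $n$. The constant $\kappa$ is
given by the next lemma.

\begin{Lemma}\label{growth}
There is $\kappa>0$ such that the following hold for all sufficiently large
$n_0$. The constants $\kappa$ and $c$ do not depend on $n_0$ or $\Omega$.
\\(A) Every $z$ is $n_0$-good. For admissible $n>n_0$,
$$\prob\big(z\text{ is $(n-1)$-good but not $n$-good}\big)\le\exp(-R_n^\eps).$$
(B) Let $n>n_0$, let $n'$ be admissible, and let
$\rho=|z-z'|\ge R_n^{1-\eps}$. The events that $z$ is $n'$-good and that $z'$ is
$n'$-good are independent. Given both of them,
$D_\Omega(z,z')>n+2m_0$ with probability at most $\exp(-cF_n\rho^{-s})$.
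\end{Lemma}

\begin{proof}
(A) For $j\le n_0$ we have $|S_j(z)|\ge r_j^d$. Proposition \ref{lead} gives
$V_j\le Cr_j^d$ for all $j$. So the first claim holds if $\kappa$ is small.

Let $n>n_0$. Condition on the edges inside $\Lambda(z,w_n)$, and suppose that $z$
is $n'$-good. Then $|S_{j\wedge n'}(z)|\ge\kappa\bar V_j$ for all $j$. For
$y\in\Omega_n(z)$, the sequence $X(y)$ is independent of the conditioning and has
the law of $X(0)$ in $\Z^d$. Count pairs as in Lemma \ref{bridge}(A), and use the
monotonicity of $\langle\cdot,\cdot\rangle$. This shows that the conditional mean
of $I_y$ is at least
$$c\,\E\min(1,\kappa Y|y-z|^{-s}).$$
Suppose that $R_n^{1-\eps/2}\le Y^{1/s}\le R_n^{1+\eps/2}$, and that $n$ is large
in terms of $\kappa$. Then at least $(\kappa Y)^\alpha/3^d$ points
$y\in\Omega_n(z)$ satisfy $|y-z|\le(\kappa Y)^{1/s}$. (In the box, move from $z$
towards the farther face in each coordinate.) By Lemma \ref{jensen}, the
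conditional mean of $Z=\sum_yI_y$ is therefore at least $c_1\kappa^\alpha V_n$,
where $c_1$ does not depend on $\kappa$. We fix $\kappa$ so small that
$c_1\kappa^\alpha\ge2\kappa$, and only then choose $n_0$.

Under the conditioning, $I_y$ depends only on the edges from $\Lambda(y,w_n)$ to
$\Lambda(y,w_n)\cup\Lambda(z,w_n)$. So the $I_y$ are independent within each
residue class of $y$ modulo $2\lfloor w_n\rfloor+1$. By (\ref{holder}), the
conditional probability that $Z<\kappa V_n$ is at most
$$\exp\big(-c\kappa V_n/w_n^d\big)=\exp\big(-R_n^{2\eps d+o(1)}\big)
\le\exp(-R_n^\eps).$$
Since $|S_n(z)|\ge Z$, this proves (A).

(B) The two events are determined in the disjoint boxes $\Lambda(z,w_n)$ and
$\Lambda(z',w_n)$. When both hold, (\ref{half}) shows that
$\bigcup_{j+k=n-1}S_{j\wedge n'}(z)\times S_{k\wedge n'}(z')$ contains at least
$\kappa^2F_n/2$ pairs. Each has length $\asymp\rho$. If any of them is an edge,
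then $D_\Omega(z,z')\le n+2m_0$ by (\ref{delay}).
\end{proof}

Thus a vertex fails to be good with probability at most
$$q(n_0)=\sum_{n>n_0}\exp(-R_n^\eps),$$
which tends to $0$ as $n_0\to\infty$. Unless we say otherwise, $n_0$ is fixed
with $q(n_0)\le1/10$.

\begin{proof}[Proof of Theorem \ref{typical}(A)]
We may assume that $n$ is large. By Lemma \ref{jensen},
$V_n\le C(\E Y)^\alpha\le CF_n^\alpha$. Conversely, if
$F_n^{1/s}/2\le|z|\le F_n^{1/s}$, then Lemma \ref{growth} gives
$\prob(D(0,z)\le n+2m_0)\ge c$. Hence $V_{n+2m_0}\ge cF_n^\alpha$. Finally,
$V_{n+2m_0}\le CV_n$ by (\ref{submult}).
\end{proof}

Since $V_{n+1}\le V_1V_n$, we obtain
\begin{equation}\label{FT}
V_{T(r)}\asymp r^d,\qquad F_{T(r)}\asymp r^s,\qquad R_{T(r)}=r^{1+o(1)},\qquad
T(r)\asymp(\log r)^\Delta
\end{equation}
as $r\to\infty$.

\section{Regularity of the growth}\label{regular}

We now draw two deterministic consequences from $a_n=\alpha\log F_n+O(1)$.

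\begin{proof}[Proof of Theorem \ref{typical}(B)]
We first show that $a_n=\ell(n)+O(\log n)$, using the notation of Proposition
\ref{lead}. Since $F_{j+k-1}\ge V_{j-1}V_{k-1}$,
\begin{equation}\label{super}
b_{j+k}\ge\alpha(b_j+b_k)-C,\qquad j,k\ge1.
\end{equation}
Iterating this with $j=k$ gives $b_n\le\ell(n)+C$.

For the other direction let $\gamma_n=h(n)-b_n$. There are infinitely many
contact points, because $h$ is unbounded and sublinear. So for large $n$ there
are consecutive contact points $1\le u<v$ with $u\le n/2\le v$. Let $j$ be the
one nearer to $n/2$, and let $k=n-j$. Then $k\in[u,v]$, so
$h(j)+h(k)=2h(n/2)$. Subtracting (\ref{super}) from (\ref{hrec}) gives
$\gamma_n\le\alpha\gamma_k+C\log n$. Since $k<n$ and $\alpha<1$, induction gives
$\gamma_n=O(\log n)$. By (\ref{hlow}), $b_n\ge\ell(n)-C\log n$. As
$\ell(n+1)-\ell(n)$ is bounded, $a_n=\ell(n)+O(\log n)$.

Define
$$\varphi(r)=\ell^{-1}(d\log r)/(\log r)^\Delta.$$
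This function is positive and continuous. The identity $\ell(2t)=2\alpha\ell(t)$
gives $\varphi(r^{2\alpha})=\varphi(r)$, which is the stated periodicity. By
(\ref{FT}), $\ell(T(r))=d\log r+O(\log\log r)$. The one-sided derivatives of
$\ell$ at $t$ lie between $(\ell(2t)-\ell(t))/t$ and $\ell(t)/t$. For
$t\asymp(\log r)^\Delta$ they are therefore $\asymp(\log r)^{1-\Delta}$, and the
claim follows.
\end{proof}

\begin{Lemma}\label{incr}
For large $r$ and $1\le K\le(\log r)^4$,
$$c(\log K-C)\le\frac{T(Kr)-T(r)}{(\log r)^{\Delta-1}}\le C(\log K+1).$$
\end{Lemma}

\begin{proof}
Let $n=T(r)$ and $t=T(Kr)-n$. Then $a_{n+t}-a_n=d\log K+O(1)$ by (\ref{FT}), and
$t=o(n)$ by Proposition \ref{lead}. Also $n^{1-\theta}\asymp(\log r)^{\Delta-1}$.
So it suffices to prove that for all integers $1\le t\le n$,
\begin{equation}\label{slope}
ctn^{\theta-1}-C\le a_{n+t}-a_n\le Ctn^{\theta-1}+C.
\end{equation}
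Fix $t$. For integers $x\ge0$ put
$$\omega^+(x)=\sup_{m\ge x}(a_{m+t}-a_m),\qquad
\omega^-(x)=\min_{0\le m\le x}(a_{m+t}-a_m).$$

Let $m\ge2x+t+1$. Summing over the smaller of the two indices,
$$F_{m+t}\le2\sum_{k\le(m+t-1)/2}\mu_kV_{m+t-1-k}\le2e^{\omega^+(x)}F_m,$$
because $m-1-k\ge x$ in this sum. Hence
$\omega^+(2x+t+1)\le\alpha\omega^+(x)+C$. By (\ref{submult}),
$\omega^+(0)\le a_t\le Ct^\theta$. Therefore
$$\omega^+\big((2^i-1)(t+1)\big)\le C\alpha^it^\theta+C.$$
Take the largest $i$ with $(2^i-1)(t+1)\le n$. Since $\alpha=2^{\theta-1}$, we
have $\alpha^i\asymp(n/t)^{\theta-1}$. This gives the upper bound in
(\ref{slope}).

Now let $1\le m\le2x$. In each term of $F_m$ the smaller index is at most $x$, so
$$F_m\le2\sum_{k\le m-1}\mu_kV_{(m-1-k)\wedge x}\le2e^{-\omega^-(x)}F_{m+t}.$$
Together with $a_t-a_0\ge\omega^-(x)\ge0$, this gives
$\omega^-(2x)\ge\alpha\omega^-(x)-C$. For $m\le t$ we have
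$\ell(m+t)-\ell(m)\ge\ell(2t)-\ell(t)$. So Proposition \ref{lead} gives
$\omega^-(t)\ge ct^\theta-C$. Therefore $\omega^-(2^it)\ge c\alpha^it^\theta-C$.
Taking the least $i$ with $2^it\ge n$ gives the lower bound in (\ref{slope}).
\end{proof}

\section{The worst starting points}\label{worst}

The box of side $N$ contains regions of diameter of order $(\log N)^{1/d}$ that
meet only lattice edges, as was noted in \cite{B2}. The estimates of this section
will show that, up to a constant, no vertex is delayed by more than this. The
first one uses a renormalization of the kind found in \cite{NS,BB}.

Fix $\sigma\in(s/2d,1)$, and $p>1$ with $2\sigma^p<1$. An \emph{$L$-block} is a
product of $d$ intervals of $\Z$, each containing between $L^\sigma$ and $L$
points.

\begin{Lemma}\label{moment}
There is $\lambda>0$ such that for every $L\ge3$ and every $L$-block $\Gamma$,
$$\E e^{\lambda(\diam\Gamma+1)}\le e^{(\log L)^p}.$$
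\end{Lemma}

\begin{proof}
Let $L_0$ be a large constant and $\lambda=1/(dL_0+1)$. The claim is trivial for
$L\le L_0$, and we use induction on $\lceil L\rceil$. For $L>L_0$ put
$l=\lceil L^\sigma\rceil$, and cut $\Gamma$ into a grid of sub-blocks with sides
in $[l,2l]$. These are $2l$-blocks. Any two of them fail to be joined by an edge
with probability at most $\exp(-cL^\delta)$, where $\delta=2d\sigma-s>0$. These
events are independent of each other and of the edges inside the sub-blocks.

Put $\Phi=(\log2l)^p$. Let $x,y\in\Gamma$ lie in different sub-blocks. Fix a
sequence $\Gamma_0,\dots,\Gamma_m$ of distinct sub-blocks, with consecutive ones
adjacent, $x\in\Gamma_0$ and $y\in\Gamma_m$. Let $I\le m-1$ be the least $i$ such
that an edge joins $\Gamma_i$ to $\Gamma_m$. Then
$\prob(I\ge i)\le\exp(-ciL^\delta)$, and
$$D_\Gamma(x,y)+1\le\sum_{i\in\{0,\dots,I\}\cup\{m\}}(\diam\Gamma_i+1).$$
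By independence and the induction hypothesis,
$$\E e^{\lambda(D_\Gamma(x,y)+1)}\le\sum_{i\ge0}e^{-ciL^\delta+(i+2)\Phi}
\le2e^{2\Phi}.$$
This bound also holds when $x,y$ lie in the same sub-block. Summing over pairs
gives $2L^{2d}e^{2\Phi}$. This is at most $e^{(\log L)^p}$ if $L_0$ is large,
since $2\sigma^p<1$ and $p>1$.
\end{proof}

\begin{Lemma}\label{escape}
For every $K\ge1$ there is $C_K$ such that the following holds for large $t$. If
$\Gamma$ is a cube of side $M\le t^K$ and $x\in\Gamma$, then with probability at
least $1-e^{-t^d}$,
$$\frac1{|\Gamma|}\sum_{y\in\Gamma}D_\Gamma(x,y)\le C_Kt.$$
\end{Lemma}

\begin{proof}
The constants in this proof may depend on $K$. We may assume $M\ge t$. For $d=1$
the claim follows from Lemma \ref{moment} and Markov's inequality, so let
$d\ge2$.

Let $\bar D(\Gamma)$ be the average of $D_\Gamma$ over all pairs of points of
$\Gamma$. Put $\rho=M/t$, and fix $\xi\in(0,1/K]$ with $1-\xi>\sigma(1+\xi)$. We
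claim that with probability at least $1-de^{-2t^d}$,
\begin{equation}\label{avg}
\bar D(\Gamma)\le Ct\rho^{-\xi/2}.
\end{equation}
This is trivial for bounded $\rho$, so let $\rho$ be large. Put
$a=\rho^{1-\xi}$ and $b=\rho^{1+\xi}\le M$. For a direction $i$, cut $\Gamma$
into a grid of bricks, with side in $[b,4b]$ in direction $i$ and sides in
$[a,4a]$ in the other directions. The bricks are $4b$-blocks, and there are at
most $(M/a)^{d-1}(M/b)$ of them. Let $Z_i$ be the sum of $\diam+1$ over all the
bricks. By Lemma \ref{moment} and independence, with probability at least
$1-e^{-2t^d}$,
$$\lambda Z_i\le(M/a)^{d-1}(M/b)(\log4b)^p+2t^d.$$

Join two independent uniform points of $\Gamma$ by changing one coordinate at a
time. The $i$-th move takes place on a uniformly distributed line in direction
$i$. Its cost is at most the sum of $\diam+1$ over the row of bricks containing
that line. Each row is chosen with probability at most $(4a/M)^{d-1}$. Since
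$M/b=t\rho^{-\xi}$ and $a/M=\rho^{-\xi}/t$,
$$\bar D(\Gamma)\le(4a/M)^{d-1}\sum_{i=1}^dZ_i
\le Ct\big(\rho^{-\xi}(\log4b)^p+\rho^{-\xi(d-1)}\big).$$
This proves (\ref{avg}).

Now choose cubes $x\in\Gamma_0\subset\dots\subset\Gamma_m=\Gamma$ with sides
$\lceil2^{i-m}M\rceil$, where $t\le2^{-m}M<2t$. As $m=O(\log t)$, the bound
(\ref{avg}) holds for all of them with probability at least $1-e^{-t^d}$. Let
$y_i$ be independent uniform points of $\Gamma_i$. Then $D_\Gamma(x,y_0)\le Ct$.
The average of $D_\Gamma(y_{i-1},y_i)$ is at most
$2^d\bar D(\Gamma_i)\le Ct2^{-i\xi/2}$. Summing over $i$ proves the lemma.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{typical}(C)]
Let $\rho=|x-y|\to\infty$, fix $K>0$, and put $n=T(K\rho)$. By (\ref{FT}),
$F_n\asymp K^s\rho^s$ and $R_n=\rho^{1+o(1)}$. In $\Z^d$ or in the torus, Lemma
\ref{bridge} gives
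\begin{equation}\label{typlow}
\prob(D(x,y)\le n)\le CK^s+o(1),\qquad \prob(D(x,y)>n)\ge e^{-CK^s}-o(1).
\end{equation}
In $\Z^d$ or in the box, Lemma \ref{growth} gives, for any large $n_0$,
\begin{equation}\label{typup}
\prob(D(x,y)\le n+2m_0)\ge(1-q(n_0))^2\big(1-e^{-cK^s}\big).
\end{equation}
By Lemma \ref{incr}, the ratio $(T(K\rho)-T(\rho))/(\log\rho)^{\Delta-1}$ is
bounded for fixed $K$. It tends to $+\infty$ or $-\infty$ if we let
$\rho\to\infty$ and then $K\to\infty$ or $K\to0$. Also
$m_0=o((\log\rho)^{\Delta-1})$.

Tightness follows from the first bound in (\ref{typlow}) with $K$ small, and from
(\ref{typup}) with $K$ and $n_0$ large. Unboundedness of the support follows from
the second bound in (\ref{typlow}) with $K$ large, and from (\ref{typup}) with
$K$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diam}]
We prove (B) first. Put $T^*=T(N(\log N)^{1/s})$.

\medskip\noindent{\em The upper bound in (B).}
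We work in the box $\Omega$. Let $t=(2d\log N)^{1/d}$, $K=12d/\eps$ and
$M=\lfloor t^K\rfloor$. Then $M^{\eps/4}\ge c(\log N)^3$. For each $x\in\Omega$
fix a cube $\Gamma(x)\subset\Omega$ of side $M$ containing $x$. Let $n_1$ be the
largest $n$ with $r_n\le M^{1/2}$, so that $R_{n_1}\ge M^{1/3}$ for large $N$.
The following four statements hold w.h.p.

\begin{enumerate}
\item For every $x$, at least $\frac34M^d$ points of $\Gamma(x)$ are within graph
distance $4C_Kt$ of $x$.

This follows from Lemma \ref{escape} and a union bound, as $e^{-t^d}=N^{-2d}$.

\item Every $\Gamma(x)$ contains at least $\frac9{20}M^d$ points that are
$n_1$-good.

Each $z$ is $n_1$-good with probability at least $9/10$, and this event is
determined inside $\Lambda(z,M^{1/2})$. By (\ref{holder}), a given cube fails
with probability at most $\exp(-cM^{d/2})$.

\item Every $n_1$-good vertex is good.

By Lemma \ref{growth}(A), a given vertex fails with probability at most
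$q(n_1)\le\exp(-M^{\eps/4})$.

\item There is a constant $A\ge1$ such that all good $z,z'$ with
$|z-z'|\ge M/20$ satisfy $D(z,z')\le T(N(A\log N)^{1/s})+2m_0$.

Let $\rho=|z-z'|\le N$ and $n=T(\rho(A\log N)^{1/s})$. Since
$\log N\le\rho^{\eps/2}$, (\ref{FT}) gives $R_n^{1-\eps}\le\rho$ and
$r_{n'}\le N/4$. It also gives $F_n\ge cA\rho^s\log N$. By Lemma
\ref{growth}(B), a given pair fails with probability at most $N^{-cA}$. This is
at most $N^{-3d}$ if $A$ is large.
\end{enumerate}

By statements 1--3, every vertex has at least $M^d/5$ good vertices within graph
distance $4C_Kt$. A set $\Lambda(z,M/20)$ has fewer points than that. So for any
$x,y$ we can choose good vertices $z$ and $z'$, within graph distance $4C_Kt$ of
$x$ and of $y$ respectively, with $|z-z'|\ge M/20$. By statement 4 and Lemma
\ref{incr},
$$\D(N)\le T\big(N(A\log N)^{1/s}\big)+2m_0+8C_Kt
\le T^*+C(\log N)^{\Delta-1}+C(\log N)^{1/d}.$$

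\medskip\noindent{\em The lower bound in (B).}
We work in the torus. Let $\delta>0$ be smaller than $\eps$ and than the constant
$c$ of Lemma \ref{bridge}(B). Put $m=\lceil N^\delta\rceil$. For $1\le i\le m$
let
$$x_i=(\lfloor iN/(4m)\rfloor,0,\dots,0),\qquad
y_i=x_i+(\lfloor N/2\rfloor,0,\dots,0).$$
These $2m$ points are at distance at least $cN^{1-\delta}$ from each other. We
give two bounds.

The first comes from an unlucky pair. Let $n=T(N(a\log N)^{1/s})$, where $a>0$ is
a small constant. Then $R_n=N^{1+o(1)}$, so the boxes of radius $w_n$ around the
$2m$ points are disjoint. Hence the events $\A_n(x_i,y_i)$ are independent. By
Lemma \ref{bridge}(A) and (\ref{FT}), each of them fails with probability at
least $N^{-Ca}$. This is at least $N^{-\delta/2}$ if $a$ is small, so w.h.p.\ one
of them fails. By Lemma \ref{bridge}(B), the probability that for some $i$ the
event $\A_n(x_i,y_i)$ fails while $D(x_i,y_i)\le n$ is at most
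$mN^{-c+o(1)}\to0$. So w.h.p.\ $\D(N)>n$, and by Lemma \ref{incr},
\begin{equation}\label{low1}
\D(N)\ge T^*-C(\log N)^{\Delta-1}.
\end{equation}

The second comes from an empty region. Let $k=\lfloor a(\log N)^{1/d}\rfloor$,
with $a>0$ a small constant. Let $E_i$ be the event that only lattice edges touch
$\Lambda(x_i,k)$. Its probability $\pi$ satisfies
$\pi\ge e^{-Ck^d}\ge N^{-\delta/2}$. For $i\ne j$,
$$\prob(E_i\cap E_j)\le\pi^2\exp\big(Ck^{2d}N^{-s(1-\delta)}\big)
=(1+o(1))\pi^2.$$
By Chebyshev's inequality, w.h.p.\ at least $m\pi/2$ of the $E_i$ occur. Now let
$n=T(N(\log N)^{-2/s})$. Let $G_i$ be the event that some point of
$\Lambda(x_i,k)$ is within graph distance $n$ of $y_i$. By Lemma \ref{bridge} and
(\ref{FT}),
$$\prob(G_i)\le Ck^d(F_n+R_n^{s-c})N^{-s}\le C/\log N.$$
The event $E_i$ is decreasing and $G_i$ is increasing. By Harris' inequality,
$\prob(E_i\cap G_i)\le C\pi/\log N$. So w.h.p.\ fewer than $m\pi/2$ of the events
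$E_i\cap G_i$ occur, and there is an $i$ for which $E_i$ occurs and $G_i$ does
not. For this $i$, the first $k$ steps of any path from $x_i$ are lattice steps
and stay in $\Lambda(x_i,k)$. Hence $D(x_i,y_i)>k+n$, and by Lemma \ref{incr},
\begin{equation}\label{low2}
\D(N)\ge T^*+c(\log N)^{1/d}-C(\log N)^{\Delta-1}\log\log N.
\end{equation}

The lower bound in (B) follows from (\ref{low1}) if $\Delta-1\ge1/d$, and from
(\ref{low2}) if $\Delta-1<1/d$.

\medskip\noindent{\em Parts (A) and (C).}
By Lemma \ref{incr},
\begin{equation}\label{gap}
T^*-T(N)\asymp(\log N)^{\Delta-1}\log\log N.
\end{equation}
Part (A) follows from (B), (\ref{gap}) and Theorem \ref{typical}(B).

For uniform $x,y$, the variable $\log(N/|x-y|)$ is tight, both in the box and in
the torus. Apply (\ref{typlow}) in the torus and (\ref{typup}) in the box, and
use Lemma \ref{incr} and the coupling of Section \ref{model}. This shows that
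$(D(x,y)-T(N))/(\log N)^{\Delta-1}$ is tight in both graphs. Together with (B)
and (\ref{gap}), this proves (C).
\end{proof}

\section{Concluding Remarks}

\subsection{Discussion}

The two terms of $\err(N)$ have different origins. The term $(\log N)^{1/d}$ is
the time needed to leave a region without shortcuts. The other term is the time
needed to raise the expected number of edges between two growing balls from order
$1$ to order $\log N$, so that no pair of vertices is left out. For
$s<2^{1/(d+1)}d$ the first term dominates, and Theorems \ref{diam}(B) and
\ref{typical}(B), with (\ref{gap}), give w.h.p.
$$\D(N)-\varphi(N)(\log N)^\Delta\asymp(\log N)^{1/d}.$$

Biskup and Lin \cite{BL} conjectured, for their continuum model, an expansion of
the typical distance that is deterministic up to $o((\log|x|)^{\Delta-1})$.
Theorem \ref{typical}(C) shows that no such expansion holds on $\Z^d$.

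\subsection{Open questions}

We have found the order of $\D(N)-D(x,y)$ but not its leading constant. For
$s\ge2^{1/(d+1)}d$, the second-order term of $\D(N)$ is expressed through $T$.
Can it be expressed through $\varphi$ alone? This would require finding the term
of order $\log n$ in $a_n-\ell(n)$.

Is $\varphi$ non-constant for every $\beta$, as Biskup and Krieger expect? By
Theorem \ref{diam}, this is now equivalent to the statement that
$\D(N)/(\log N)^\Delta$ never converges in probability.

Finally, our proofs use the lattice edges. What is the diameter of the largest
cluster of supercritical long-range percolation when these edges are random too?

\end{document}
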